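\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The Interior of Typical Self-Affine Sets]
{Continuous Refinable Functions and the Interior of Typical Self-Affine Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
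A refinement equation can have a nontrivial continuous solution of compact
support only if the attractor of the associated iterated function system has
interior points. Feng and Feng conjectured that the attractor of
$\{T_ix+a_i\}$ in $\R^n$ has interior points for almost all translations
whenever $\|T_i\|<1/2$ and $\sum|\det T_i|>1$. We prove this conjecture in every
dimension for all matrices without a common proper invariant subspace, and
hence for generic matrices. The interior comes from a H\"older continuous
refinable function supported in the attractor.
\end{abstract}

\maketitle

\section{Introduction}

Let $T_1,\dots,T_m$ be invertible contracting $n\times n$ real matrices, let
$a=(a_1,\dots,a_m)\in\R^{mn}$, and put $f_i(x)=T_ix+a_i$. For a word
$w=i_1\cdots i_k$ write $f_w=f_{i_1}\circ\cdots\circ f_{i_k}$ and
$T_w=T_{i_1}\cdots T_{i_k}$. We consider {\em refinement equations}
\begin{equation}\label{1.1}
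   F(x)=\sum_{w\in\W}c_w\,F\bigl(f_w^{-1}(x)\bigr),
\end{equation}
where $\W$ is a finite set of words of equal length. When the $T_i$ coincide,
this is the classical equation with a finite mask and one dilation matrix.
A compactly supported solution of \eqref{1.1} is supported in the
{\em attractor} $K^a$, the nonempty compact set with $K^a=\bigcup_if_i(K^a)$.

In the classical case regularity is always limited. Daubechies and Lagarias
\cite{DL} proved that a nontrivial compactly supported solution is never
$C^\infty$ for integer data on the line, and Wang and Xu \cite{WX} proved this for
all dimensions, dilations and translations. Much less is known in the opposite
direction once the lattice structure is lost. The first question is whether any
equation \eqref{1.1} has a nontrivial continuous solution of compact support.
For this, $K^a$ must have interior points. Positive Lebesgue measure does not
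guarantee them \cite{CJPPS}.

Put $Z=\sum_i|\det T_i|$. If $Z<1$ then $K^a$ is a null set for every $a$.
Suppose that all $\|T_i\|<1/2$. Building on the work of Falconer \cite{Fal} and
Solomyak \cite{Sol} on dimension, Jordan, Pollicott and Simon \cite{JPS} showed
that $Z>1$ gives $K^a$ positive measure for almost every $a$. Feng and Feng
\cite{FF} conjectured that $Z>1$ also gives interior points for almost every $a$.
They proved the conclusion when
$$
   \sum_{|w|=k}\|T_w^{-1}\|^{-n}\,|\det T_w|>1\quad\text{for some }k,
$$
and when the matrices commute and $\sum_i|\det T_i|^2>1$. For similarities with
ratio $t$ these conditions ask for more than $t^{-2n}$ maps, while the conjecture
asks for more than $t^{-n}$. The square is the price of passing from $L^2$
estimates to continuity. It appears in the same way for Bernoulli convolutions,
where the $L^q$ theory of Shmerkin \cite{Shm19} gives continuity for typical ratios
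above $1/\sqrt2$; see \cite{KK} for recent explicit examples. Interior points for
special overlapping families were found in \cite{Shm06,HS}.

We prove the conjecture, with its sharp threshold, for all irreducible tuples of
matrices. These form an open set of full measure among all tuples.

\begin{theorem}\label{main}
Let $T_1,\dots,T_m$ be invertible $n\times n$ real matrices with $\|T_i\|<1/2$ and
$\sum_i|\det T_i|>1$. Assume that they have no common invariant subspace other
than $\{0\}$ and $\R^n$. Then $K^a$ has nonempty interior for Lebesgue almost
every $a\in\R^{mn}$.

More precisely, for almost every $a$ there is a set $\W$ of words of equal length
such that \eqref{1.1}, with the constant mask $c_w=1/\sum_{u\in\W}|\det T_u|$, has a
nonnegative H\"older continuous solution supported in $K^a$ with integral one.
\end{theorem}

No conformality, domination or strong irreducibility is assumed. The reducible
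case of the conjecture is not settled here.

In Section 2 we choose $\W$ so that every large family of overlapping pieces
reacts to a change of $a$ in all directions. In Section 3 we study the cascade
iterates of \eqref{1.1}. Where their high frequency part is nearly as large as the
triangle inequality allows, the phases of sibling pieces must agree at most
scales, and this nearly determines $a$. It follows that for almost every $a$
there are very few such points. In Section 4 we show that one such point would
produce many, so that there are none. The count of parameters is modelled on the
argument of Erd\H{o}s \cite{Erd} and Kahane \cite{Kah}, carried out along a branch
of the cascade instead of on the Fourier transform. The comparison of phases is
in the spirit of Dolgopyat \cite{Dol}.

\section{Choice of the Mask}

From now on the $T_i$ are as in Theorem \ref{main}, and
$\alpha=\min_i\|T_i^{-1}\|^{-1}$. It suffices to treat
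$a\in\mathbb A=\{a:|a_i|<r\text{ for all }i\}$ for a fixed $r$. Then
\begin{equation}\label{2.1}
   |f_w(y)|\le 2^{-|w|}|y|+2r ,
\end{equation}
so each $f_i$ maps the closed ball $B=\{|y|\le4r\}$ into itself. The letters $C,c$
denote positive constants that depend only on the $T_i$ and $r$. Frequencies
$\xi$ are row vectors.

For a finite or infinite word $\om$ let $\om|k$ be its prefix of length $k$, and put
$$
   U^i_\om=\sum_{k\ge0:\ \om_{k+1}=i}T_{\om|k}.
$$
Thus $\|U^i_\om\|\le2$, $U^i_{u\om}=U^i_u+T_uU^i_\om$ and $f_w(0)=\sum_iU_w^ia_i$.
The coding map on $\Sigma=\{1,\dots,m\}^{\mathbb N}$ is $\pi\om=\sum_iU^i_\om a_i$.
The shift on $\Sigma$ is $\sigma$. Our first lemma is from \cite{Fal,Sol}.

\begin{lemma}\label{trans}
If $\om_1\ne\om_1'$, then $\|(U^i_\om-U^i_{\om'})^{-1}\|\le C$ for some $i$.
\end{lemma}
\begin{proof}
For $i=\om_1$ and $i=\om_1'$ the differences are $I+X$ and $-I+X'$, where
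$\|X\|+\|X'\|\le2\beta/(1-\beta)<2$ and $\beta=\max\|T_j\|$. One of $\|X\|,\|X'\|$ is
therefore at most $\beta/(1-\beta)<1$.
\end{proof}

Let $\PP$ be the Bernoulli measure on $\Sigma$ with weights $|\det T_i|/Z$, and let
$\nu=\pi_*\PP$. By \cite[Proposition 4.4]{JPS}, if $\|T_i\|<1/2$ and a measure on
$\Sigma$ gives each cylinder $[u]$ mass $O(|\det T_u|^{s/n})$ for some $s>n$, then
its image under $\pi$ is absolutely continuous for almost every $a$. Hence $\nu$
has a density $h$ for almost every $a$, and in this section we consider only such $a$.

The image of $\PP|_{[u]}$ has density $h_u=Z^{-|u|}h\circ f_u^{-1}$. The
conditional measure $\mu_x$ of $\PP$ on $\pi^{-1}(x)$ is given by
$\mu_x[u]=h_u(x)/h(x)$. Consequently, for almost every $\om$ and all $k$,
\begin{equation}\label{2.2}
   \mu_{\pi\om}[\om|k]=Z^{-k}\,\frac{h(\pi\sigma^k\om)}{h(\pi\om)}>0,\qquad
   (\om|k)\,\supp\mu_{\pi\sigma^k\om}\subset\supp\mu_{\pi\om}.
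\end{equation}
Let $\fm_a$ be the restriction of $\int\mu_x\times\mu_x\,h(x)^2dx$ to
$\{(\om,\om'):\om_1\ne\om_1'\}$.

\begin{lemma}\label{pairs}
We have $\fm_a\ne0$. If $\cN$ is a $\PP\times\PP$-null Borel set, then
$\fm_a(\cN)=0$ for almost every $a\in\mathbb A$.
\end{lemma}
\begin{proof}
If $\fm_a=0$, the sets $f_i(\{h>0\})$ are essentially disjoint subsets of
$\{h>0\}$, which forces $Z\le1$. Next let $u_1\ne u_1'$. By Lebesgue
differentiation and Fatou's lemma, $\fm_a([u]\times[u'])=\int h_uh_{u'}$ is at most
$$
   C\liminf_{t\to0}t^{-n}\,(\PP\times\PP)
   \{(\om,\om')\in[u]\times[u']:|\pi\om-\pi\om'|\le t\}.
$$
By Lemma \ref{trans}, the set of $a\in\mathbb A$ with $|\pi\om-\pi\om'|\le t$ has
measure at most $Ct^n$. So $\int_{\mathbb A}\fm_a\,da\le C\,\PP\times\PP$ on products of
cylinders, and hence on Borel sets.
\end{proof}

A {\em field} is a measurable map $E$ from $\Sigma$ to the subspaces of $\R^n$ with
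$E(\om)=T_{\om_1}E(\sigma\om)$ almost surely. Its dimension is almost surely
constant. The field is {\em proper} if this dimension is neither $0$ nor $n$. The
next proof uses Furstenberg's martingale argument \cite{Fur}.

\begin{lemma}\label{fields}
There is a $\PP\times\PP$-null Borel set $\cN$ with the following property. For each
proper field $E$ there is a set of full measure on which $E(\om)=E(\om')$
implies $(\om,\om')\in\cN$.
\end{lemma}
\begin{proof}
We may assume that proper fields exist. Let $E$ be a nonzero field. The smallest
subspace that contains $E$ almost surely is invariant under all $T_i$, so it is
$\R^n$. The conditional law of $E(\om)$ given $\om|k$ is the law of
$T_{\om|k}E(\om')$, with $\om'$ independent of $\om$. By martingale convergence, for
almost every $\om$ we have $T_{\om|k}E(\om')\to E(\om)$ in probability with respect
to $\om'$. So every limit point $\Pi$ of $T_{\om|k}/\|T_{\om|k}\|$ satisfies
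$\Pi E(\om')\subset E(\om)$ for almost every $\om'$, whence $\Pi\R^n\subset E(\om)$.

Thus two nonzero fields have nonzero intersection. The same argument for
orthogonal complements and the inverse transposes of the $T_i$ shows that the sum
of two proper fields is proper. If $E_-$ and $E_+$ are proper fields of least and
greatest dimension, then $E_-\subset E\subset E_+$ almost surely for every
proper $E$.

Put $\cN=\{(\om,\om'):E_-(\om')\subset E_+(\om)\}$. It remains to show that
$\PP(E_-\subset V)=0$ for every subspace $V\ne\R^n$. Otherwise there are cylinders
$[u_j]$ on which this event has conditional probability tending to $1$, that is,
$\PP(E_-\subset T_{u_j}^{-1}V)\to1$. A limit point of the subspaces $T_{u_j}^{-1}V$
then contains $E_-$ almost surely, which we have seen is impossible.
\end{proof}

We shall vary a single translation $a_i$. Once $i$ is chosen we write $U=U^i$.

\begin{definition}
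A set $\U$ of words is {\em $t$-rigid} if, whenever a unit row vector $\xi_u$ and a
unit column vector $v_u$ are assigned to each $u\in\U$, there are $u,b\in\U$ with
$|\xi_u(U_b-U_u)v_b|\ge t$.
\end{definition}

A set that contains a $t$-rigid set is $t$-rigid. The vector $\xi_u$ must be allowed
to depend on $u$, since overlapping pieces may be thin in different directions.

\begin{lemma}\label{rigid}
For almost every $a\in\mathbb A$ there is an index $i$ such that, for $\nu$-almost
every $x$, $\supp\mu_x$ contains a finite set that is $t$-rigid for some $t>0$.
\end{lemma}
\begin{proof}
Take $a$ with $\fm_a(\cN)=0$, where $\cN$ is as in Lemma \ref{fields}. By Lemmas
\ref{trans} and \ref{pairs} we can choose $i$ so that $U_\om-U_{\om'}$ is invertible
on a set of positive $\fm_a$-measure. Let $L(x)$ be the linear span of the matrices
$U_\om-U_{\om'}$ with $\om,\om'\in\supp\mu_x$.

\smallskip\noindent
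{\bf Claim 1:} {\em For almost every $x$, $L(x)v=\R^n$ for all $v\ne0$.}

By \eqref{2.2}, $L(\pi\om)\supset T_{\om_1}L(\pi\sigma\om)$. The dimensions of the two
sides have the same distribution, so equality holds almost surely. The compact
set of unit vectors $v$ with $L(\pi\om)v\ne\R^n$ is thus shift invariant, and so it
is almost surely constant. If $v$ belongs to it, then $E(\om)=L(\pi\om)v$ is a
field, and it is proper by the choice of $i$. Since $E$ depends only on $\pi\om$,
Lemma \ref{fields} shows that $\fm_a$ is carried by $\cN$. This contradicts
$\fm_a\ne0$.

\smallskip
Call a subspace $\K\subset\R^n\times\R^n$ {\em degenerate at $x$} if, for every
$\om\in\supp\mu_x$, the map $(y,v)\mapsto y-U_\om v$ from $\K$ to $\R^n$ is neither
injective nor surjective.

\smallskip\noindent
{\bf Claim 2:} {\em For almost every $x$, no subspace is degenerate at $x$.}

By Poincar\'e recurrence, for almost every $\om$ there are $k_j\to\infty$ with
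$\mu_{\pi\sigma^{k_j}\om}\to\mu_{\pi\om}$ weakly. Fix $x$ such that Claim 1 holds and
such that $\mu_x$-almost every $\om$ has this property and satisfies \eqref{2.2} and
$\pi\om=x$. Suppose that there are degenerate subspaces at $x$. Choose one for
which $\K_0=\{y:(y,0)\in\K\}$ has the largest dimension. For $\om$ as above,
\eqref{2.2} shows that
$$
   \K^{(k)}=\bigl\{\bigl(T_{\om|k}^{-1}(y-U_{\om|k}v),\,v\bigr):(y,v)\in\K\bigr\}
$$
is degenerate at $\pi\sigma^k\om$. Failure to have maximal rank is a closed
condition, and each point of $\supp\mu_x$ is a limit of points of
$\supp\mu_{\pi\sigma^{k_j}\om}$. So any limit point $\K'$ of $\K^{(k_j)}$ is degenerate
at $x$.

By non-injectivity there is $(y,v)\in\K$ with $v\ne0$. If $y-U_\om v\notin\K_0$, then
the distance from $T_{\om|k}^{-1}(y-U_{\om|k}v)$ to $T_{\om|k}^{-1}\K_0$ tends to
infinity, and so $\dim\K_0'>\dim\K_0$. This is impossible. Hence
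$y-U_\om v\in\K_0$ for $\mu_x$-almost every $\om$, and by continuity
$L(x)v\subset\K_0$. Then $\K_0=\R^n$, contradicting non-surjectivity.

\smallskip
Finally suppose that no finite subset of $\supp\mu_x$ is $t$-rigid for any $t>0$.
By compactness of products of spheres there are unit vectors with
$\xi_u(U_b-U_u)v_b=0$ for all $u,b\in\supp\mu_x$. Then
$\{(y,v):\xi_u(y-U_uv)=0\text{ for all }u\}$ is degenerate at $x$. By Claim 2 this
happens only on a null set.
\end{proof}

\begin{theorem}\label{mask}
For almost every $a^0\in\mathbb A$ there is an index $i$ with the following
property. For every $\gamma\in(0,1)$ there are arbitrarily large $\ell$, a set $\W$
of words of length $\ell$, a number $H\ge\ell^2$ and a neighborhood
$\mathcal O\subset\mathbb A$ of $a^0$ such that
$$
   Y:=\sum_{w\in\W}|\det T_w|\ge Z^\ell/2,
$$
and such that for all $a\in\mathcal O$ and $x\in\R^n$ the set
$\W_x=\{w\in\W:x\in f_w(B)\}$ satisfies:
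\begin{enumerate}
\item[(i)] $\#\W_x\le YH$;
\item[(ii)] a subset of $\W_x$ that is not $2^{-\ell/3}$-rigid has at most
$YH^{-3/\gamma}$ elements.
\end{enumerate}
\end{theorem}
\begin{proof}
If finitely many sets $f_w(B)$ have empty intersection at $a^0$, they have empty
intersection for nearby $a$. So it suffices to work at $a=a^0$.

By Lemma \ref{rigid}, for some $t>0$ the set $\supp\mu_x$ contains a $3t$-rigid set
for all $x$ in a set of $\nu$-measure greater than $1/2$. Fix $k$ with
$4\cdot2^{-k}\le t$. Altering words beyond their first $k$ letters changes
$U_b-U_u$ by at most $t$ when we truncate, and by at most $t$ when we extend. Hence
for some $t_0>0$ the set $\{u:|u|=k,\ \mu_x[u]>2t_0\}$ is $2t$-rigid for all $x$ in a
set of measure greater than $1/2$.

The function $\log\mu_{\pi\om}[\om|k]$ is integrable. By \eqref{2.2} it differs from
$-k\log Z$ by a coboundary, so its mean is $-k\log Z$. Let $\delta>0$. Mix the vector
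$(\mu_x[u])_{|u|=k}$ with a small multiple of the uniform vector, and approximate
the result in $L^1(\nu)$. This gives a continuous probability vector
$(q_u(x))_{|u|=k}$ on $\R^n$, with entries bounded away from zero, such that
$$
   \int\log q_{\om|k}(\pi\om)\,d\PP>-k\log Z-\delta ,
$$
and such that the open set $G=\{x:\{u:q_u(x)>t_0\}\text{ is $2t$-rigid}\}$ has
$\nu(G)>1/2$.

Define $\ep_0$ by $\alpha^{\ep_0}=2^{-1/4}$ and let $\ell=Jk$. For $w=u_1\cdots u_J$ with
$|u_j|=k$, put $x_j=f_{u_1\cdots u_j}^{-1}(x)$ and
$q(w,x)=\prod_{j=0}^{J-1}q_{u_{j+1}}(x_j)$. Then $\sum_wq(w,x)=1$. Let $\W$ consist of
those $w$ such that, for all $x\in f_w(B)$,
$$
   q(w,x)\ge Z^{-\ell}e^{-\delta J},\qquad \#\{j<\ep_0J:x_j\in G\}\ge\ep_0J/2 .
$$
If $w=\om|\ell$, then $|x_j-\pi\sigma^{jk}\om|\le C2^{-(J-j)k}$. By the ergodic theorem,
$\PP(\om|\ell\in\W)\to1$ as $J\to\infty$. This probability is $Y/Z^\ell$. So for large $J$
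we have $Y\ge Z^\ell/2$, and (i) holds with $H=2e^{\delta J}\ge\ell^2$.

Let $\U\subset\W_x$ fail to be $2^{-\ell/3}$-rigid. Consider a prefix
$w'=u_1\cdots u_j$ with $j<\ep_0J$ and $x_j\in G$. If every $w'u$ with $q_u(x_j)>t_0$
extended to a word of $\U$, then $\U$ would be $t\alpha^{jk}$-rigid. But
$t\alpha^{jk}\ge t2^{-\ell/4}\ge2^{-\ell/3}$ for large $J$. So at each such prefix a
continuation of weight greater than $t_0$ is missing from $\U$. It follows that
$\sum_{w\in\U}q(w,x)\le(1-t_0)^{\ep_0J/2}$, and therefore
$\#\U\le YH(1-t_0)^{\ep_0J/2}$. Since $t_0$ does not depend on $\delta$, (ii) holds when
$\delta$ is small and $J$ is large.
\end{proof}

\section{Points of Large Oscillation}

Fix $\gamma,i,\ell,\W,H,\mathcal O$ as in Theorem \ref{mask}, with $\mathcal O$ a product
of balls. From now on ``rigid'' means $2^{-\ell/3}$-rigid. We use $\W$ as the
alphabet, so that for $\om\in\W^N$ the word $\om|k$ consists of the first $k$
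elements of $\W$ in $\om$. Freeze all translations except $v=a_i$, which ranges over
a ball $I$. Then $f_\om(0)=S_\om+U_\om v$ with $S_\om$ independent of $v$. Put
$p_\om=|\det T_\om|/Y^N$, and define the cascade operator and its growth rate by
$$
   \cP g=Y^{-1}\sum_{w\in\W}g\circ f_w^{-1},\qquad
   \rho=\rho(v)=\lim_{N\to\infty}\|\cP^N\one_B\|_\infty^{1/N}.
$$
The limit exists by submultiplicativity, and $\rho\ge1$ because $\cP$ preserves
integrals.

Fix a Schwartz function $\varphi\ge0$ that is positive on $B$, with $\int\varphi=1$ and
$\supp\widehat\varphi\subset\{|\xi|\le1\}$. Put $F_N=\cP^N\varphi$. Let $\chi$ be smooth, equal
to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $R$ a power of $2$, let $\Delta_R$
be the Fourier multiplier with symbol $\chi(\xi/R)-\chi(2\xi/R)$. Note that
$\Delta_RF_N=0$ when $R>2\alpha^{-\ell N}$.

\begin{theorem}\label{few}
There is a constant $C_0$, depending only on the $T_i$ and $r$, with the following
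property. Let $\ell$ be large in terms of $\gamma$, and let $\ep>0$ be small enough.
Then for almost every $v\in I$, all large $N$ and all $R\ge2^{\ell N/3}$, the set
$$
   \{x:|\Delta_RF_N(x)|\ge\rho^Ne^{-\ep N}\}
$$
can be covered by $e^{C_0\gamma\ell N}$ balls of radius $1/R$.
\end{theorem}

The proof occupies this section. Fix $N$ and $R$ with
$2^{\ell N/3}\le R\le2\alpha^{-\ell N}$. The constants $C,c$ still depend only on the
$T_i$ and $r$; in particular they do not depend on $\ell$. The constants implied by
$\lesssim$ may also depend on $\W$ and on the small parameters, and on $v$ when $v$ is
fixed. They never depend on $N$, $R$ or $x$.

We first cut $\Delta_RF_N$ into wave packets. Write
$\langle\xi\rangle=\max(1,|\xi|)$. For $\om\in\W^N$ the norms
$$
   |\xi'|^*_{\xi}=\max_{0\le k\le N}\frac{|\xi'T_{\om|k}|}{\langle\xi T_{\om|k}\rangle}
$$
vary slowly: if $|\xi''-\xi|^*_\xi\le1/2$, the norms at $\xi$ and $\xi''$ agree within a
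factor of $2$. Let $\kappa>0$ be a small constant, to be fixed in Lemma \ref{peak}. By
\cite[Theorem 1.4.10]{Hor} there is a smooth partition of unity $(\chi_\la)$
subordinate to a boundedly overlapping cover by cells
$\{|\xi-\xi_\la|^*_{\xi_\la}\le\kappa\}$. Its derivatives, measured in the norm
$|\cdot|^*_{\xi_\la}$, are bounded in terms of $n$, $\kappa$ and their order only.

We regard $\om$ as part of the index $\la$. For $z=(x,v)\in\R^{2n}$ put
$y_\la(z)=x-S_\om-U_\om v$ and
$$
   \psi_\la(z)=\frac{p_\om}{(2\pi)^n}\int\chi_\la(\xi)\bigl(\chi(\xi/R)-\chi(2\xi/R)\bigr)
   \widehat\varphi(\xi T_\om)\,e^{\ii\xi y_\la(z)}\,d\xi .
$$
The indices with $\psi_\la\ne0$ are called {\em leaves}. We have
$\Delta_RF_N(x)=\sum_\la\psi_\la(x,v)$.

Let $\mathbb D$ be the unit ball of $\R^n$. Let $\Omega_\la$ be the convex hull of the
ellipsoids $T_{\om|k}\mathbb D/\langle\xi_\la T_{\om|k}\rangle$, $0\le k\le N$, and let
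$|\cdot|_\la$ be the norm with unit ball $\Omega_\la$. This norm is dual to
$|\cdot|^*_{\xi_\la}$. For any fixed $M$, integration by parts gives
\begin{equation}\label{3.1}
   |\psi_\la(z)|\lesssim\frac{\Phi_\la(z)}{1+|y_\la(z)|_\la},\qquad\text{where}\quad
   \Phi_\la(z)=\frac{p_\om}{|\Omega_\la|}\,\bigl(1+|y_\la(z)|_\la\bigr)^{-M}.
\end{equation}

\begin{lemma}\label{count}
There is $M$, depending only on $m$ and $n$, such that the following hold for
$z=(x,v)$ with $v\in I$ fixed.
\begin{enumerate}
\item[(a)] Each $\om$ carries $\lesssim N^{2n}$ leaves.
\item[(b)] $\sum_\la\Phi_\la(z)\lesssim\rho^Ne^{\ep N}$ for every $\ep>0$.
\item[(c)] Let $J\subset\{0,\dots,N-1\}$. Suppose that a non-rigid set
$\U(u)\subset\W$ is given for each $u\in\W^k$, $k\in J$. Then the sum of $\Phi_\la(z)$
over the leaves with $\om_{k+1}\in\U(\om|k)$ for all $k\in J$ is
$\lesssim N^{C}H^{N-3\#J/\gamma}$.
\end{enumerate}
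\end{lemma}
\begin{proof}
Among the vectors $T_{\om|k}e/\langle\xi_\la T_{\om|k}\rangle$, with $e$ in the standard
basis, choose $n$ with the largest determinant in absolute value. Up to dilation
by a constant, $\Omega_\la$ contains and is contained in the parallelepiped that they
span. So $\Omega_\la$ is comparable to
\begin{equation}\label{3.2}
   \sum_{j=1}^n[-s_j,s_j]\,T_{\om|k_j}e_j ,
\end{equation}
where the $e_j$ are standard basis vectors and the $s_j\in[c/R,1]$ are powers of $2$.
Call $(k_j,e_j,s_j)_j$ the {\em label} of $\la$. There are $\lesssim N^{2n}$ labels.

The cell of $\la$ has volume comparable to $1/|\Omega_\la|$. By bounded overlap, the
number of leaves over $\om$ is therefore
$$
   \lesssim\sum_{(k_j,e_j)_j}\int_{|\xi|\le CR}
   \frac{|\det(T_{\om|k_1}e_1,\dots,T_{\om|k_n}e_n)|}
        {\prod_j\langle\xi T_{\om|k_j}e_j\rangle}\,d\xi
   \lesssim N^n(\log R)^n .
$$
This proves (a).

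Fix a label and a dyadic $D\ge1$. Let the $t_j$ be independent and uniform on
$[-C'Ds_j,C'Ds_j]$, with $C'$ a large constant. We have $T_\om\mathbb D\subset C\Omega_\la$
and $|f_\om(B)|=|B|Y^Np_\om$. So if $\la$ has this label and $|y_\la(z)|_\la\le D$, then
$$
   \frac{p_\om}{|\Omega_\la|}\lesssim D^nY^{-N}\,{\rm Prob}
   \Bigl(x-\sum_jt_jT_{\om|k_j}e_j\in f_\om(B)\Bigr).
$$
Fix the $t_j$. We count the words $\om$ for which this event occurs. The point
$$
   x_k=f_{\om|k}^{-1}\Bigl(x-\sum_{k_j\le k}t_jT_{\om|k_j}e_j\Bigr)
$$
depends only on $\om|k$. We have $x_N\in B$ and
$x_k=f_{\om_{k+1}}(x_{k+1}+\sum_{k_j=k+1}t_je_j)$. By \eqref{2.1}, it follows that
$x_k=f_{\om_{k+1}}(x_{k+1})$ and $x_{k+1}\in B$, except when $k$ lies in one of $n$ fixed
intervals, each containing at most $2+\ell^{-1}\log_2(CD)$ integers. At these
exceptional steps we allow all of the at most $m^\ell$ letters. Together they
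contribute a factor $\lesssim D^{n\log_2m}$.

A run of $s$ other steps can be filled in at most $Y^s\|\cP^s\one_B\|_\infty$ ways, and
there are at most $n+1$ such runs. So the count is
$\lesssim D^{n\log_2m}(Y\rho e^{\ep/2})^N$. Take $M>n+n\log_2m$, sum over $D$ and the
labels, and use (a). This gives (b).

For (c), note that $\om_{k+1}\in\W_{x_k}$ at each non-exceptional step. By Theorem
\ref{mask} this leaves at most $YH$ choices, and at most $YH^{-3/\gamma}$ if $k\in J$.
The latter number is at least $1$, since a single word is not rigid. So the count
is $\lesssim D^{n\log_2m}Y^NH^{N-3\#J/\gamma}$, and we sum as before.
\end{proof}

Next we arrange the leaves in a tree. Choose a rounding map $\theta$ with
$\theta(\xi)=0$ for $|\xi|<4$ and $|\xi-\theta(\xi)|\le\kappa|\theta(\xi)|$ otherwise, taking
at most $C$ values in each dyadic shell. For a leaf $\la$ put
$\theta_k=\theta(\xi_\la T_{\om|k})$. Let $k^*\le N$ be the first $k$ with $\theta_k=0$. For
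$k\le k^*$, the {\em node} $A=A_k(\la)$ is the set of leaves that have the same
$\om|k$ and the same $\theta_0,\dots,\theta_k$ as $\la$. The nodes $A_{k+1}$ contained in it
are its {\em children}. A node with $\theta_k=0$ is {\em terminal}. There are at most
$C$ roots $A_0$. Given $A_k$ and $\om_{k+1}$, there are at most $C\ell$ possible values
of $\theta_{k+1}$.

Put $R_A=R_k=\langle\theta_k\rangle$, $T_A=T_{\om|k}$, $U_A=U_{\om|k}$ and
$V_A=\sum_{\la\in A}\psi_\la$. For small $\kappa$ and a child $A'$ of $A$,
\begin{equation}\label{3.3}
   c\alpha^\ell R_A\le R_{A'}\le R_A/2,\qquad\text{and}\quad
   R_{A'}\le2^{1-\ell}R_A\ \text{ if $A'$ is not terminal.}
\end{equation}
Let $\Omega_A$ be the convex hull of the sets $T_{\om|j}\mathbb D/R_j$, $j\le k$, and let
$|\cdot|_A$ be the corresponding norm. Thus $\Omega_A\subset\Omega_{A'}$, and
$\Omega_A\subset C\Omega_\la$ for $\la\in A$. On $\R^{2n}$ we use the norm
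$$
   \|(x,v)\|_A=|x-U_Av|_A+4R_A|v| .
$$
If $u$ extends $\om|k$, then $|(U_u-U_A)v|_A\le2R_A|v|$. It follows that
\begin{equation}\label{3.4}
   \|\cdot\|_{A'}\le\|\cdot\|_A,\qquad |x-U_\om v|_A\le\|(x,v)\|_A\quad(\la\in A).
\end{equation}

Call $z$ a {\em peak} of $A$ if $V_A(z)\ne0$ and
$$
   |V_A(z+\zeta)|\le2\bigl(1+\kappa\|\zeta\|_A\bigr)^{M+2}\,|V_A(z)|
   \quad\text{for all }\zeta\in\R^{2n}.
$$
At a peak define the row vector $\xi_A(z)={\rm Im}\,(\nabla_xV_A(z)/V_A(z))$.

\begin{lemma}\label{peak}
The constant $\kappa$ can be chosen, depending only on $M$, so that the following
holds. If $A'$ is a child of $A$ and $z$ is a peak of $A'$, then
$|\xi_{A'}(z)T_A|\ge R_A/2$, and for $\|\zeta\|_{A'}\le1$,
$$
   \Bigl|\frac{\partial_\zeta V_{A'}(z)}{V_{A'}(z)}\Bigr|\le C\|\zeta\|_{A'},\qquad
   \Bigl|\frac{V_{A'}(z+\zeta)-\partial_\zeta V_{A'}(z)}{V_{A'}(z)}-1\Bigr|
   \le C\|\zeta\|_{A'}^2 .
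$$
\end{lemma}
\begin{proof}
Suppose that a bounded function $g$ on $\R$ has spectrum in $[-s,s]$, where
$s\ge\kappa$, and that $|g(t)|\le2(1+\kappa|t|)^{M+2}$. Convolution with a reproducing
kernel at scale $1/s$ gives $|g^{(j)}(t)|\le C_Ms^j$ for $|t|\le1$ and $j=1,2$.

The frequencies $\xi$ that occur in the leaves of $A'$ satisfy
$|\xi T_{\om|j}|\le5R_j$ at $A'$ and at its ancestors. By \eqref{3.4}, the function
$g(t)=V_{A'}(z+t\zeta)/V_{A'}(z)$ has spectrum in $[-5,5]$ when $\|\zeta\|_{A'}\le1$. This
gives the two displayed bounds.

These frequencies also satisfy $|\xi T_A-\theta|\le3\kappa R_A$, where $\theta$ is the last
rounded frequency of $A$. Take $\zeta=(T_Ae/R_A,0)$ with $|e|=1$. Then
$g(t)e^{-\ii t\theta e/R_A}$ has spectrum in $[-3\kappa,3\kappa]$. Hence
$|\xi_{A'}(z)T_A-\theta|\le3C_M\kappa R_A$, which is at most $R_A/2$ for small $\kappa$.
\end{proof}

We now introduce parameters $\eta_1$, $\eta$ and $\ep$, chosen in this order, each
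small in terms of $\W$, $\gamma$ and the preceding ones.

\begin{definition}
Let $A$ be a non-terminal node with $V_A(z)\ne0$, and let
$s_A(z)=\sum|V_{A'}(z)|$, summed over the children of $A$.
\begin{itemize}
\item $A$ is {\em aligned} at $z$ if $|V_A(z)|\ge(1-\eta^2\eta_1^2)\,s_A(z)$.
\item A child $A'$ is {\em heavy} at $z$ if it is not terminal, $z$ is a peak of
$A'$, and $|V_{A'}(z)|\ge\eta_1s_A(z)$.
\item A heavy child $A'$ is {\em pinned} at $z$ if for every unit vector $e$ there is
a heavy child $A''$ with
$|\xi_{A''}(z)(U_{A'}-U_{A''})e|\ge2^{-\ell/2}R_A$.
\end{itemize}
The step from $A$ to $A'$ is {\em good} at $z$ if $A$ is aligned and $A'$ is pinned.
\end{definition}

Let $\U(A,z)\subset\W$ be the set of last letters of the heavy children that are not
pinned. This set is not rigid. Indeed, choose one such child $A'$ for each of its
letters. Assign to the letter the normalized vector $\xi_{A'}(z)T_A$ and a unit
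vector $e$ for which pinning fails. By Lemma \ref{peak}, all the quantities in the
definition of rigidity are then less than $2\cdot2^{-\ell/2}\le2^{-\ell/3}$.

If $V_A(z)\ne0$ and $z$ is not a peak of $A$, fix a vector $\zeta(A,z)$ that violates
the peak inequality. Given a leaf $\la$ and a point $z_0$, define points $z_k$ as
follows. If $z_k$ is a peak of $A_{k+1}$, put $z_{k+1}=z_k$. Otherwise put
$z_{k+1}=z_k+\zeta_k$ with $\zeta_k=\zeta(A_{k+1},z_k)$, and call this step a {\em move}.
We consider only pairs $(\la,z_0)$ for which no $V_{A_k}(z_k)$ or $V_{A_{k+1}}(z_k)$
vanishes. Put
$$
   \Gamma=\bigl(1+|y_\la(z_0)|_\la\bigr)\prod_{\text{moves}}
   2\bigl(1+\kappa\|\zeta_k\|_{A_{k+1}}\bigr).
$$
We say that $\la$ is {\em coherent} at $z_0$ if $\Gamma\le e^{3\ep N}$ and the step from
$A_k$ to $A_{k+1}$ is good at $z_k$ for all but at most $5\gamma N$ values of $k<k^*$.

\begin{lemma}\label{many}
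Fix $v\in I$, and let $N$ be large. If $|\Delta_RF_N(x)|\ge\frac12\rho^Ne^{-\ep N}$, then
the sum of $\Phi_\la(x,v)$ over the leaves coherent at $(x,v)$ is $\gtrsim e^{-\ep N}$.
\end{lemma}
\begin{proof}
Let $z_0=(x,v)$. Some root satisfies $|V_{A_0}(z_0)|\ge c\rho^Ne^{-\ep N}$. Choose a
random leaf below it. At $(A_k,z_k)$, pass to the child $A'$ with probability
$|V_{A'}(z_k)|/s_{A_k}(z_k)$. At the terminal node, choose a leaf with probability
proportional to $|\psi_\la(z_{k^*})|$. The resulting law $Q$ satisfies
$$
   Q(\la)\le\frac{|\psi_\la(z_{k^*})|}{|V_{A_0}(z_0)|}\,
   \prod_{k<k^*}\frac{|V_{A_k}(z_k)|}{s_{A_k}(z_k)}\,
   \prod_{k<k^*}\frac{|V_{A_{k+1}}(z_k)|}{|V_{A_{k+1}}(z_{k+1})|}.
$$
By \eqref{3.4},
$$
   1+|y_\la(z_0)|_\la\lesssim\bigl(1+|y_\la(z_{k^*})|_\la\bigr)
   \prod_{\text{moves}}\bigl(1+\kappa\|\zeta_k\|_{A_{k+1}}\bigr).
$$
We combine this with \eqref{3.1} and the gain made at each move. If $b$ is the
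number of $k$ for which $A_k$ is not aligned at $z_k$, we obtain
\begin{equation}\label{3.5}
   Q(\la)\lesssim\rho^{-N}e^{\ep N}\,\Phi_\la(z_0)\,(1-\eta^2\eta_1^2)^b\,\Gamma^{-1}.
\end{equation}
By Lemma \ref{count}(b), for small $\ep$ the events $\Gamma>e^{3\ep N}$ and $b>\gamma N$ have
probability $o(1)$. Outside the first event there are at most $5\ep N\le\gamma N$ moves.

A node has at most $C\ell m^\ell$ children. So the expected number of steps taken with
probability less than $\eta_1$ is at most $C\ell m^\ell\eta_1N\le\gamma N/4$. With
probability at least $3/4$ there are at most $\gamma N$ such steps.

It remains to consider the steps to heavy children that are not pinned. Suppose
that they include a set $J$ of $\lceil\gamma N\rceil$ steps. Given $A_k$ and $\om_{k+1}$,
record $\theta_{k+1}$ by an integer between $1$ and $C\ell$. There are at most
$2^N(C\ell)^N\le H^N$ choices of $J$ and of this sequence of integers. Once they are
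fixed, $A_k$ and $z_k$ are functions of $\om|k$, and $\om_{k+1}\in\U(A_k,z_k)$ for $k\in J$.
By Lemma \ref{count}(c) and \eqref{3.5}, all these leaves together have probability
$\lesssim e^{\ep N}H^N\cdot N^CH^{-2N}=o(1)$.

Apart from the last step, every step that is not good is of one of the four kinds
just counted. So the coherent leaves have probability at least $1/2$. Now apply
\eqref{3.5} and $\rho\ge1$.
\end{proof}

The next lemma says that a good step locally determines the parameter.

\begin{lemma}\label{two}
Let $\la\in A'$, and let the step from $A$ to $A'$ be good at both $z$ and $\tilde z$.
Write $\tilde z-z=(U_\om v'+y',\,v')$. If $|y'|_A\le\eta$ and $R_A|v'|\le2^{-\ell}$, then
$R_A|v'|\le C2^{\ell/2}\eta$.
\end{lemma}
\begin{proof}
Put $\tau=R_A|v'|$, so that $\|\tilde z-z\|_A\le\eta+6\tau$. Let $A''$ be any child that is
heavy at $z$. Split $\tilde z-z$ as
$$
   \bigl((U_{A'}-U_{A''})v',\,0\bigr)+\bigl(U_{A''}v',\,v'\bigr)
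   +\bigl((U_\om-U_{A'})v'+y',\,0\bigr).
$$
In the norm $\|\cdot\|_{A''}$ the second term is at most $2^{3-\ell}\tau$, by \eqref{3.3}.
The third is at most $2^{1-\ell}\tau+\eta$. So Lemma \ref{peak} gives
$\frac12\le|V_{A''}(\tilde z)/V_{A''}(z)|\le2$ and
\begin{equation}\label{3.6}
   \Bigl|\arg\frac{V_{A''}(\tilde z)}{V_{A''}(z)}-\xi_{A''}(z)(U_{A'}-U_{A''})v'\Bigr|
   \le C(2^{-\ell}\tau+\eta).
\end{equation}
This applies in particular to $A''=A'$.

Now take the child $A''$ that pins $A'$ at $z$ in the direction of $v'$. We have
$$
   |V_{A''}(\tilde z)|\ge\tfrac12\eta_1|V_{A'}(z)|\ge\tfrac14\eta_1|V_{A'}(\tilde z)|
   \ge\tfrac14\eta_1^2\,s_A(\tilde z).
$$
Thus at both points $|V_{A'}|$ and $|V_{A''}|$ are at least $\eta_1^2s_A/4$. Alignment
gives $|V_{A'}|+|V_{A''}|-|V_{A'}+V_{A''}|\le\eta^2\eta_1^2s_A$. Hence
$|\arg(V_{A'}/V_{A''})|\le C\eta$ at both points. Comparing \eqref{3.6} for $A'$ and for
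$A''$, we get $2^{-\ell/2}\tau\le C(2^{-\ell}\tau+\eta)$. For large $\ell$ the lemma follows.
\end{proof}

\begin{lemma}\label{small}
For each leaf $\la$, the points of $\R^n\times I$ at which $\la$ is coherent lie in a
Borel set $\mathcal X_\la$ with
$|\mathcal X_\la|\lesssim|\Omega_\la|\,R^{-n}e^{C\gamma\ell N}$.
\end{lemma}
\begin{proof}
We use the volume preserving coordinates $(y,v)$, where $y=y_\la(z)$. Sort the
coherent points $z_0$ by the set of good steps and by integers $d_k$. Here $d_k=0$ if
step $k$ is not a move, and otherwise $d_k\ge1$ is least with
$\|\zeta_k\|_{A_{k+1}}\le2^{d_k}$. Since $\Gamma\le e^{3\ep N}$ we have
$\sum d_k\le C\ep N\le N$. So there are at most $C^N$ classes. Fix one, and let $X_k$ be
the set of points $z_k$ that arise from it.

Let $\delta=c\alpha^\ell2^{-\ell}$, with $c$ as in \eqref{3.3}. A {\em $k$-box} is a translate of
$$
   \{(y,v):|y|_{A_k}\le\eta/2,\ R_k|v|\le\delta/2\}.
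$$
Let $n_k$ be the least number of $k$-boxes that cover $X_k$. On $X_{k^*}$ we have
$|y|_\la+|v|\lesssim e^{6\ep N}$. So
$n_{k^*}\lesssim e^{C\ep N}|\Omega_\la|/|\Omega_{A_{k^*}}|$.

We pass from $k+1$ to $k$. If step $k$ is not a move, then $X_k=X_{k+1}$. If it is a
move, then by \eqref{3.4} the set $X_k$ is covered by
$(C2^{d_k}/(\eta\delta))^{2n}\,n_{k+1}$ boxes of level $k+1$. Each box of level $k+1$ is
covered by $C|\Omega_{A_{k+1}}|/|\Omega_{A_k}|$ translates of
$$
   \{(y,v):|y|_{A_k}\le\eta/2,\ R_{k+1}|v|\le\delta/2\}.
$$
Each such translate is covered by $C\alpha^{-n\ell}$ boxes of level $k$. If the step is
good, one box is enough for the part that lies in $X_k$. Indeed, two points of this
part satisfy the hypotheses of Lemma \ref{two}, by the choice of $\delta$, and
$C2^{\ell/2}\eta\le\delta/2$ for small $\eta$.

For small $\ep$ the factors from the moves, together with $e^{C\ep N}$, have product at
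most $e^N$. Hence
$$
   n_0\lesssim C^N\alpha^{-5n\gamma\ell N}\,|\Omega_\la|/|\Omega_{A_0}| .
$$
A $0$-box has volume $\lesssim|\Omega_{A_0}|R^{-n}$, and $C^N\le e^{\gamma\ell N}$ for large
$\ell$. Take for $\mathcal X_\la$ the union of the $0$-boxes over all classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{few}]
Put $\Xi=\sum_\la\Phi_\la\one_{\mathcal X_\la}$. We have $\Phi_\la\le p_\om/|\Omega_\la|$ and
$\sum_\om p_\om=1$. So Lemmas \ref{count}(a) and \ref{small} give
$$
   \int_I\int_{\R^n}\Xi(x,v)\,dx\,dv\lesssim N^{2n}R^{-n}e^{C\gamma\ell N}.
$$
For each $N$ there are $\lesssim N$ values of $R$. By Markov's inequality and the
Borel--Cantelli lemma, for almost every $v$, all large $N$ and all these $R$ we have
$\int\Xi\,dx\le R^{-n}e^{(C+1)\gamma\ell N}$. By Lemma \ref{many}, the set where
$|\Delta_RF_N|\ge\frac12\rho^Ne^{-\ep N}$ then has measure
$\lesssim R^{-n}e^{(C+1)\gamma\ell N+\ep N}$.

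Lemma \ref{count}(b) and Bernstein's inequality give
$\|\nabla\Delta_RF_N\|_\infty\lesssim R\rho^Ne^{\ep N}$. So this set contains a ball of radius
$\gtrsim e^{-2\ep N}/R$ about each point where $|\Delta_RF_N|\ge\rho^Ne^{-\ep N}$. A maximal
$1/R$-separated set of such points therefore has at most $e^{(C+2)\gamma\ell N}$
elements, when $\ep$ is small and $N$ is large.
\end{proof}

\section{Proof of Main Theorem}
\setcounter{equation}{0}

If there are few points of large oscillation, their preimages must nearly
coincide again and again. Our last lemma rules this out. In it, lengths refer to
the original alphabet.

\begin{lemma}\label{merge}
There are an integer $C_1$ and a constant $C_2$ such that, for almost every
$a\in\mathbb A$ and all large $k$, the inequalities
\begin{equation}\label{4.1}
   |f_t(y)-f_{t'}(y)|\le e^{-C_2k},\qquad |f_{uwt}(y)-f_{u'wt}(y)|\le e^{-C_2k}
\end{equation}
have no solution with $y\in B$, words $t\ne t'$ and $u\ne u'$ of length $k$, and a word
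$w$ of length $C_1k$.
\end{lemma}
\begin{proof}
Choose $C_1$ with $2^{-C_1}<\alpha m^{-3}$, and put $\delta=e^{-C_2k}$. The two differences in
\eqref{4.1} are linear maps $\Lambda_1,\Lambda_2$ of $(a,y)$, with bounded norms. The set
$$
   \{a\in\mathbb A:|\Lambda_1(a,y)|\le\delta\text{ for some }y\in B\}
$$
is convex and symmetric. By the Borel--Cantelli lemma we may discard the pairs
$(t,t')$ for which it has measure at most $m^{-3k}$. For the other pairs it contains
the ball of radius $cm^{-3k}$ about the origin.

Apply Lemma \ref{trans} after removing the common prefix of $u$ and $u'$. It gives a
point $a$ in this ball with $|\Lambda_2(a,0)|\ge c(\alpha m^{-3})^k$. The variable $y\in B$
changes $\Lambda_2$ by at most $C2^{-C_1k}$. So for large $k$ there is a bounded vector
$z=(a,y)$ with $|\Lambda_1z|\le\delta$ and $|\Lambda_2z|\ge c(\alpha m^{-3})^k$.

By Lemma \ref{trans} again, $\Lambda_1$ has a right inverse of norm at most $C\alpha^{-k}$.
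If $C_2$ is large, we may thus correct $z$ so that $\Lambda_1z=0$, keeping the lower
bound for $|\Lambda_2z|$ with a smaller $c$. Hence $\Lambda_1$ and one coordinate of $\Lambda_2$
form a map onto $\R^{n+1}$ with a right inverse of norm at most $e^{C_3k}$, where $C_3$
does not depend on $C_2$.

The points $(a,y)$ of a fixed bounded set with $|\Lambda_1|,|\Lambda_2|\le3\delta$ therefore
have volume at most $C(e^{C_3k}\delta)^{n+1}$. Each $a$ for which \eqref{4.1} is solvable
contributes a ball of radius $\delta$ in the variable $y$. So these $a$ have measure at
most $Ce^{(n+1)C_3k}\delta$. For large $C_2$ this is summable over $k$ and the
$m^{(C_1+4)k}$ choices of words.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $c_1>0$ with $(C_1+2)c_1\le1/2$ and $C_2c_1<\frac14\log2$. Then choose $\gamma\in(0,1)$
with $16C_0\gamma\le c_1\log Z$. For almost every $a^0$, Theorem \ref{mask} provides $\W$
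and $\mathcal O$, with $\ell$ so large that Theorem \ref{few} applies and $Y\ge Z^{\ell/2}$.
Countably many of the sets $\mathcal O$ cover almost all of $\mathbb A$.

The set of $a\in\mathcal O$ for which the self-affine measure of $(f_w,p_w)_{w\in\W}$ has a
H\"older density is Borel, since it is a countable union of closed sets. By
Fubini's theorem it suffices to show that it contains every $a$ for which the
conclusions of Theorem \ref{few} and Lemma \ref{merge} hold. Fix such an $a$, and put
$$
   G_N=F_{N+1}-F_N=\cP^Ng,\qquad g=\cP\varphi-\varphi .
$$

We first dispose of the low frequencies. Let $R$ be the largest power of $2$ not
exceeding $2^{\ell N/2}$, and let $k_R$ be the kernel with Fourier transform $\chi(\xi/R)$.
Since $\int g=0$,
$$
   k_R*G_N(x)=\sum_{\om\in\W^N}p_\om\int\bigl[k_R(x-f_\om(y))-k_R(x-f_\om(0))\bigr]g(y)\,dy .
$$
Let $\Psi(x)=R^n(1+R|x|)^{-n-1}$. As $R\|T_\om\|\le2^{-\ell N/2}$ and $g$ is a Schwartz function,
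$$
   |k_R*G_N|\lesssim2^{-\ell N/2}\,\Psi*\cP^N\one_B\lesssim2^{-\ell N/2}\|\cP^N\one_B\|_\infty .
$$
The rest of $G_N$ is a sum of $\lesssim N$ dyadic pieces of $F_N$ and $F_{N+1}$. Put
$\ep'=\ep/30$. Lemma \ref{count}(b) gives $\|G_N\|_\infty\lesssim\rho^Ne^{\ep'N}$. By Theorem
\ref{few}, for large $N$,
\begin{equation}\label{4.2}
   \{|G_N|\ge\rho^Ne^{-\ep N/2}\}\ \text{ is covered by }e^{2C_0\gamma\ell N}
   \text{ balls of radius }2^{-\ell N/2}.
\end{equation}
Also, by \eqref{2.1}, $\sup_{x\notin B}|G_N(x)|$ decays faster than any exponential.

Next we pass from a point to its preimages. Let $N$ be large, $N'\le N$,
$N'-j\ge N/2$ and $s\le5$. Suppose that $|G_{N'}(x)|\ge\rho^{N'}e^{-s\ep'N}$. We claim that at
least $Y^je^{-(s+2)\ep'N}$ words $u\in\W^j$ satisfy
\begin{equation}\label{4.3}
   f_u^{-1}(x)\in B,\qquad |G_{N'-j}(f_u^{-1}(x))|\ge\rho^{N'-j}e^{-(s+2)\ep'N}.
\end{equation}
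Indeed, $G_{N'}(x)=Y^{-j}\sum_uG_{N'-j}(f_u^{-1}(x))$. The terms with $f_u^{-1}(x)\notin B$ are
negligible. The other terms that violate \eqref{4.3} contribute at most
$$
   \|\cP^j\one_B\|_\infty\,\rho^{N'-j}e^{-(s+2)\ep'N}\lesssim\rho^{N'}e^{-(s+1)\ep'N}.
$$
Each remaining term is $\lesssim Y^{-j}\rho^{N'}e^{\ep'N}$, and the claim follows.

Now suppose that $|G_N(x)|\ge\rho^Ne^{-\ep'N}$ for some $x$ and some large $N$. Put
$j=\lfloor c_1N\rfloor$. By the choice of $\gamma$, and for small $\ep$, we have
$Y^je^{-7\ep'N}>e^{2C_0\gamma\ell N}$. So by the claim with $s=1$ and by \eqref{4.2}, two distinct
words $u,u'\in\W^j$ satisfying \eqref{4.3} have $f_u^{-1}(x)$ and $f_{u'}^{-1}(x)$ in one ball
of radius $2^{-\ell N/4}$. Put $x'=f_u^{-1}(x)$. Since $f_{u'}$ is a contraction,
$$
   |f_u(x')-f_{u'}(x')|\le2\cdot2^{-\ell N/4}\le e^{-C_2\ell j}.
$$
The claim at $x'$, with $s=3$ and length $C_1j$, gives a word $w\in\W^{C_1j}$. Put
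$x''=f_w^{-1}(x')$. The claim at $x''$ with $s=5$, together with \eqref{4.2}, gives distinct
$t,t'\in\W^j$ such that $y=f_t^{-1}(x'')\in B$ and $|f_t(y)-f_{t'}(y)|\le e^{-C_2\ell j}$. As
$x'=f_{wt}(y)$, this is a solution of \eqref{4.1} with $k=\ell j$, a contradiction.

We conclude that $\|G_N\|_\infty\le(\rho e^{-\ep'})^N$ for all large $N$. Since $\varphi$ is
positive on $B$,
$$
   \|\cP^N\one_B\|_\infty\lesssim\|F_N\|_\infty\lesssim N\max(1,\rho e^{-\ep'})^N .
$$
This forces $\rho=1$. So $F_N$ converges uniformly to a function $F$, with
$\|F-F_N\|_\infty\lesssim e^{-\ep'N}$. As $\|\nabla F_N\|_\infty\lesssim(m/\alpha)^{\ell N}$, the limit is
H\"older continuous. The measures $F_N\,dx$ converge weakly to the self-affine measure
of $(f_w,p_w)_{w\in\W}$. Hence $F$ is its density. It is nonnegative, has integral one,
is supported in $K^a$ and satisfies $F=\cP F$. The nonempty open set $\{F>0\}$ lies
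in $K^a$.
\end{proof}

\begin{remark}
For similarities with ratios $r_i<1/2$ whose orthogonal parts act irreducibly,
Theorem \ref{main} lowers the condition $\sum r_i^{2n}>1$ of \cite{FF} to $\sum r_i^n>1$. In
all cases covered by the theorem $K^a$ is the closure of its interior, since the
images of an interior ball under the maps $f_w$ accumulate at every point of $K^a$.
\end{remark}

\begin{remark}
Irreducibility is used only to prove Lemma \ref{rigid}. That lemma fails for
reducible tuples, such as diagonal matrices with $n\ge2$, and the conjecture of Feng
and Feng is not decided here for them. Also, the mask in Theorem \ref{main} is
adapted to $a$. We do not claim that the measure $\nu$, which uses all words, has a
continuous density.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CJPPS} M. Cs\"ornyei, T. Jordan, M. Pollicott, D. Preiss and B. Solomyak,
{\em Positive-measure self-similar sets without interior},
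Ergodic Theory Dynam. Systems {\bf 26} (2006), 755--758.

\bibitem{DL} I. Daubechies and J. C. Lagarias,
{\em Two-scale difference equations I. Existence and global regularity of solutions},
SIAM J. Math. Anal. {\bf 22} (1991), 1388--1410.

\bibitem{Dol} D. Dolgopyat, {\em On decay of correlations in Anosov flows},
Ann. of Math. {\bf 147} (1998), 357--390.

\bibitem{Erd} P. Erd\H{o}s,
{\em On the smoothness properties of a family of Bernoulli convolutions},
Amer. J. Math. {\bf 62} (1940), 180--186.

\bibitem{Fal} K. J. Falconer, {\em The Hausdorff dimension of self-affine fractals},
Math. Proc. Cambridge Philos. Soc. {\bf 103} (1988), 339--350.

\bibitem{FF} D.-J. Feng and Z. Feng,
{\em Typical self-affine sets with non-empty interior}, arXiv:2209.09126.

\bibitem{Fur} H. Furstenberg, {\em Noncommuting random products},
Trans. Amer. Math. Soc. {\bf 108} (1963), 377--428.

\bibitem{HS} K. G. Hare and N. Sidorov,
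{\em Two-dimensional self-affine sets with interior points, and the set of uniqueness},
Nonlinearity {\bf 29} (2016), 1--26.

\bibitem{Hor} L. H\"ormander,
{\em The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{JPS} T. Jordan, M. Pollicott and K. Simon,
{\em Hausdorff dimension for randomly perturbed self affine attractors},
Comm. Math. Phys. {\bf 270} (2007), 519--544.

\bibitem{Kah} J.-P. Kahane, {\em Sur la distribution de certaines s\'eries al\'eatoires},
Bull. Soc. Math. France, M\'em. {\bf 25} (1971), 119--122.

\bibitem{KK} S. Kittle and C. Kogler,
{\em On $L^p$ density of self-similar measures and Bernoulli convolutions},
arXiv:2611.17277.

\bibitem{Shm06} P. Shmerkin, {\em Overlapping self-affine sets},
Indiana Univ. Math. J. {\bf 55} (2006), 1291--1331.

\bibitem{Shm19} P. Shmerkin,
{\em On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$
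norms of convolutions}, Ann. of Math. {\bf 189} (2019), 319--391.

\bibitem{Sol} B. Solomyak, {\em Measure and dimension for some fractal families},
Math. Proc. Cambridge Philos. Soc. {\bf 124} (1998), 531--546.

\bibitem{WX} Y. Wang and Z. Xu, {\em The regularity of refinable functions},
Appl. Comput. Harmon. Anal. {\bf 34} (2013), 142--147.

\end{thebibliography}

\end{document}
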